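\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mbP}{\mathbb P}
\newcommand{\clC}{\mathcal C}
\newcommand{\clE}{\mathcal E}
\newcommand{\clG}{\mathcal G}
\newcommand{\clK}{\mathcal K}
\newcommand{\clL}{\mathcal L}
\newcommand{\clR}{\mathcal R}
\newcommand{\clS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\detp}{\operatorname{det}_p}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}

\begin{document}

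\title[Resonance points and purity of spectrum]{Resonance points and purity of\\ absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Resonance point, singular spectral shift function, continuum Anderson model, absolutely continuous spectrum}
\subjclass[2020]{Primary 47A55; Secondary 47B80, 35J10}

\begin{abstract}
Let $H_\omega=-\Delta+\sum_{n\in\Z^d}\omega_n u(\cdot-n)$ be the Anderson operator on $L_2(\R^d)$. Here $u\geq0$ is a bounded compactly supported bump, and the $\omega_n$ are uniformly bounded independent random variables with densities, which may depend on $n$. We prove that there is a non-random Borel set $\Sigma$ such that almost surely the spectrum of $H_\omega$ is purely absolutely continuous on $\Sigma$ and purely singular off $\Sigma$. There is no restriction on the dimension, the energy or the strength of the disorder. For single-site perturbations of rank one this is a theorem of Jak\v si\'c and Last. For abstract perturbations of higher rank it is false.

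The result follows from a dichotomy for Azamov's resonance points: at almost every energy, either all of them are real or none is. In particular, the singular and the absolutely continuous spectral shift functions live on disjoint non-random sets.

As an application, the absolutely continuous spectrum found by Denisov for slowly decaying random potentials on $\R^3$ is shown to be pure.
\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

The starting point of this paper is Azamov's description \cite{Az2} of the singular spectral shift function in terms of real resonance points. We first recall what is needed to pose the question which we answer.

For a self-adjoint operator $H$ we write $R_z(H)=(H-z)^{-1}$. Its spectral projections are $E^H_X$, and $P^{(a)}(H)$, $P^{(s)}(H)$ are the projections onto its absolutely continuous and singular subspaces. An \emph{essential support} of the absolutely continuous spectrum is a Borel set $\Sigma$ with $E^H_{\R\setminus\Sigma}P^{(a)}(H)=0$ which is minimal up to Lebesgue null sets.

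A number $r\in\C$ is a \emph{resonance point} of a compact operator $B$ if $1+rB$ is not invertible. Its \emph{multiplicity} is the algebraic multiplicity of the eigenvalue $-1/r$, and it is \emph{simple} if this is one. For a perturbation $V=F^*F$, the relevant operator is the boundary value $T_{\lambda+i0}$ of
$$
  T_z=FR_z(H)F^*.
$$
The spectral shift function $\xi$ of the pair $H,H+V$ is the density of the measure
\begin{equation}\label{F:xi}
  X\mapsto\int_0^1\Tr\big(VE_X^{H+sV}\big)\,ds .
\end{equation}
Its parts $\xi^{(a)}$ and $\xi^{(s)}$ are obtained by inserting $P^{(a)}(H+sV)$ or $P^{(s)}(H+sV)$ under the trace \cite{Az1}. For trace class $V$ it is proved in \cite{Az2} that $\xi^{(s)}(\lambda)$ is the sum of the resonance indices of the resonance points of $T_{\lambda+i0}$ in $[0,1]$; see \cite{Az3,AD} for extensions. So real resonance points record the passage of singular spectrum through $\lambda$. Absolutely continuous spectrum at $\lambda$ is recorded by the condition $\Im T_{\lambda+i0}\neq0$.

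Can the two occur at the same energies? If $V$ has rank one they cannot, because $T_{\lambda+i0}$ is a number. In the example of \cite[\S4]{Az2}, for instance, $\xi^{(s)}$ is non-zero on a part of the absolutely continuous spectrum which is disjoint from its essential support. For higher rank they can, as direct sums show.

For random operators this is the question whether localized and extended states can coexist, which Mott's principle \cite{Mo} denies. Jak\v si\'c and Last \cite{JL} proved the principle for operators $H_0+\sum\omega_n\scal{\delta_n}{\cdot}\delta_n$, including the Anderson model on $\Z^d$: almost surely there is no singular spectrum in the essential support of the absolutely continuous spectrum. Their proof rests on the rank being one. For finite rank, Mallick \cite{Ma} extended their theorem on the equivalence of spectral measures at different sites, but this no longer implies purity. For infinite rank, spectral averaging \cite{CH} and its recent refinements \cite{LST} remove singular spectrum from a given null set, but not from a set of positive measure. To our knowledge, the question has remained open for the Anderson model on $\R^d$ for every $d\geq2$.

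We now fix the model. Let $d\geq1$. Let $u\geq0$ be a bounded compactly supported function on $\R^d$ which is positive a.e.\ on some ball. Put $u_n=u(\cdot-n)$ and
$$
  H_\omega=-\Delta+V_\omega,\qquad V_\omega=\sum_{n\in\Z^d}\omega_nu_n,\qquad \omega\in\Omega:=[-M,M]^{\Z^d}.
$$
Let $\mbP$ be a Borel probability measure on $\Omega$ with the following property.
\begin{itemize}
\item[(AC)] For every $n$, the conditional distribution of $\omega_n$ given the other coordinates is almost surely absolutely continuous.
\end{itemize}
Let $\clK=L_2(\{u>0\})$ and define $F_n\colon L_2(\R^d)\to\clK$ by $F_nf=u^{1/2}f(\cdot+n)$, so that $F_n^*F_n=u_n$. Put
$$
  T^{mn}_z(\omega)=F_mR_z(H_\omega)F_n^*,\qquad T_z(\omega)=T^{00}_z(\omega).
$$
Let $\Sigma_\omega$ be the set of $\lambda$ for which $T_{\lambda+i0}(\omega)$ exists and is not self-adjoint. It is an essential support of the absolutely continuous spectrum of $H_\omega$ (Lemma \ref{L:cyclic}). Our main result is the following.

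\medskip
\noindent{\bf Theorem.} {\it Assume {\rm(AC)}.
\begin{enumerate}
\item[(i)] For a.e.\ $(\lambda,\omega)$, the operator $T_{\lambda+i0}(\omega)$ either is self-adjoint or has no real resonance points.
\item[(ii)] Let $X\subset\R$ be a Borel set. For a.e.\ $\omega$ such that $X\setminus\Sigma_\omega$ is Lebesgue null, $H_\omega$ has no singular spectrum in $X$, that is, $E^{H_\omega}_XP^{(s)}(H_\omega)=0$.
\item[(iii)] If the $\omega_n$ are independent, then there is a non-random Borel set $\Sigma$ such that almost surely
$$
  P^{(a)}(H_\omega)=E^{H_\omega}_\Sigma,\qquad P^{(s)}(H_\omega)=E^{H_\omega}_{\R\setminus\Sigma}.
$$
\end{enumerate}}
\medskip

The supports of the $u_n$ need not cover $\R^d$. The variances of the $\omega_n$ may tend to zero at any rate, so decaying random potentials are included. The theorem does not assert that absolutely continuous spectrum exists. It also does not cover sign-changing $u$, or a background potential which is not of the form $\sum c_nu_n$.

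Part (i) is proved as follows. As in \cite{JL}, we vary the coupling constants at two sites $0$ and $n$. The resonance points then form a curve in $\C^2$ (Section \ref{S:curve}). For non-real $z$ and large $n$, this curve is close to a grid of lines, one for each resonance point of either site. We show that the crossings along one line of the grid are opened into necks (Section \ref{S:off}). A real resonance point almost surely stays real when $\omega_n$ is varied. This property spreads through the necks, from site $0$ to site $n$ and back to every other resonance point of site $0$ (Section \ref{S:main}). The difficulty is that the curve is transcendental, so that its necks might escape to infinity as $z$ approaches the real axis. We exclude this by following them along a Brownian path (Section \ref{S:BM}).

Several ingredients are borrowed. Brownian motion is a classical tool for boundary values \cite{Du}. Lemma \ref{L:lift} is a pathwise form of the principle that a branch of an analytic multifunction can be lost only over a polar set \cite{Au}; such points are called absorbing in \cite{Az4}. Analytic continuation of simple Birman--Schwinger eigenvalues is used in \cite{NNS}, and first order perturbation of a cluster which does not split is used in \cite{DE}. The picture of nodes opening into necks is familiar from Fermi curves \cite{GKT}.

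The last section gives an application, and an example in a strip where the theorem fails.

\section{Resonance curve}\label{S:curve}

Put $p=d+1$. We write $\clL_p$ for the Schatten class and $\detp$ for the regularized determinant \cite[Chapter 9]{Si2}. This determinant is holomorphic on $\clL_p$ and is multiplicative up to a non-vanishing holomorphic factor. So its zeros can be found from Schur complements in the usual way. The resonance points of $B\in\clL_p$ are the zeros of $s\mapsto\detp(1+sB)$, with the same multiplicities.

Let $\clS\subset\clL_p(\clK)\times\C$ be the set of pairs $(B,r)$ where $r$ is a simple resonance point of $B$. A subset is relatively compact in $\clS$ exactly when $B$ stays in a compact set, $r$ is bounded, and the derivative of the determinant at $r$ is bounded away from zero.

\subsection{Definition of resonance curve}
Let $A\in\clL_p(\clK\oplus\clK)$ have blocks $A^{ab}$, $a,b\in\{0,1\}$. For $s=(s_0,s_1)\in\C^2$ put $S=\diag(s_0,s_1)$ and $D_A(s)=\detp(1+SA)$.

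\begin{defn}
The \emph{resonance curve} of $A$ is $\clC(A)=\{s: D_A(s)=0\}$. Its \emph{real part} $\clR(A)$ is the set of $s\in\C^2$ for which there is $\Phi\neq0$ with
$$
  (1+SA)\Phi=0,\qquad(\Im A)\Phi=0.
$$
\end{defn}

Let $\{a,b\}=\{0,1\}$ and let $r$ be a simple resonance point of $A^{aa}$. On the axis $s_b=0$ we have $D_A=\detp(1+s_aA^{aa})$. So near the point $s_a=r$, $s_b=0$ the curve is the graph of a holomorphic function of $s_b$. We say that $r$ is \emph{persistent} for $A$ if the germ of this graph lies in $\clR(A)$.

\begin{lemma}\label{L:R}
{\rm(i)} If $A_j\to A$, $q_j\to q$ and $q_j\in\clR(A_j)$, then $q\in\clR(A)$.

{\rm(ii)} $\clR(A)$ is an analytic subset of $\C^2$. In particular, a connected smooth complex curve lies in $\clR(A)$ if an arc of it does.

{\rm(iii)} A persistent resonance point is real. If $\Im A\geq0$, then $\clC(A)\cap\R^2\subset\clR(A)$.

{\rm(iv)} Let $A_j\to A$, let $\ell\subset\clC(A)$ be a complex line, and let $q,q'\in\ell$ be points where $dD_A\neq0$. Suppose that $\clC(A_j)$ and $\clR(A_j)$ coincide in a fixed neighbourhood of $q$ for all large $j$. Then the same holds at $q'$.
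\end{lemma}
\begin{proof}
(i) Unit vectors with $\Phi_j=-S_jA_j\Phi_j$ form a relatively compact sequence.

(ii) Let $N$ be the kernel of $1+SA$ at a given point. By the Lyapunov--Schmidt reduction, at nearby points $s$ the kernel lies in the range of a holomorphic family of injective maps $L(s)$ defined on $N$. So $\clR(A)$ is locally the set where the holomorphic family $\big((1+SA)L(s),(\Im A)L(s)\big)$ is not injective. As $\dim N<\infty$, this set is analytic.

(iii) If $(r,0)\in\clR(A)$, then $\Phi=(\phi,0)$, and $\scal{\Phi}{A\Phi}=-\norm\phi^2/r$ is real. The other axis is similar. If $S$ is real and $\Phi=-SA\Phi$, then $\scal{\Phi}{A\Phi}=-\scal{SA\Phi}{A\Phi}$ is real. For $\Im A\geq0$ this gives $(\Im A)\Phi=0$.

(iv) The derivative of $D_A$ in a direction transversal to $\ell$ is a non-zero entire function on $\ell$. Join $q$ to $q'$ by a simple arc in $\ell$ which avoids its zeros. Near this arc, $\clC(A_j)$ is a connected graph for large $j$. Now use (ii).
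\end{proof}

A \emph{node} of $\clC(A)$ is a non-degenerate critical point $q$ of $D_A$ with $D_A(q)=0$. For $A'$ close to $A$, the function $D_{A'}$ has a unique critical point near $q$, and its critical value $c(A')$ is holomorphic in $A'$. By the Morse lemma with parameters,
\begin{equation}\label{F:Morse}
  D_{A'}=xy+c(A')
\end{equation}
on a fixed bidisc, in coordinates which depend holomorphically on $A'$. If $c(A')\neq0$, then the part of $\clC(A')$ in this bidisc is a connected smooth annulus, which we call a \emph{neck}. As $A'\to A$, it converges to the union of the two branches of the node.

\begin{prop}\label{P:lines}
Let $\Im A\geq0$, and suppose that for some $C$
\begin{equation}\label{F:star}
  \norm{A^{10}\phi}\leq C\scal{\phi}{(\Im A^{00})\phi}^{1/2},\qquad\phi\in\clK.
\end{equation}
Then every connected smooth complex curve in $\clR(A)$ lies in a line $s_a=r$, for some $a\in\{0,1\}$ and $r\in\R$. Moreover, with $b=1-a$, there is $\phi\neq0$ such that
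$$
  (1+rA^{aa})\phi=0,\qquad A^{ba}\phi=0.
$$
\end{prop}
\begin{proof}
For a point $s$ of the curve, let $\Phi=(\phi,\psi)$ be as in the definition of $\clR(A)$.

(A) Suppose that $s_1$ is not constant on the curve. Write $(\Im A)^{1/2}\Phi=Y_0\phi+Y_1\psi$. The operator $Y_1$ is compact, and (\ref{F:star}) gives $A^{10}=WY_0$ with $W$ bounded. If $1+s_1A^{11}$ is invertible, then $\psi=-s_1(1+s_1A^{11})^{-1}WY_0\phi$. The equality $Y_0\phi+Y_1\psi=0$ becomes
$$
  \big(1-s_1Y_1(1+s_1A^{11})^{-1}W\big)Y_0\phi=0.
$$
The operator in brackets is the identity at $s_1=0$. By the analytic Fredholm theorem it is invertible for all but countably many $s_1$. For these values we get $Y_0\phi=0$, and so $A^{10}\phi=0$, $\psi=0$ and $(1+s_0A^{00})\phi=0$. Thus $s_0$ is a real resonance point of $A^{00}$. Resonance points are isolated, so $s_0$ is constant.

(B) Suppose that $s_1=r$ on the curve. Since $A\Phi=A^*\Phi$, both $D_A$ and $D_{A^*}$ vanish on an open subset of the line $s_1=r$, and hence at $(0,r)$. So $-1/r$ is an eigenvalue of both $A^{11}$ and its adjoint. As $\Im A^{11}\geq0$, it is real. Take a point of the curve with $s_0\notin\R$. Then $0=\Im\scal{\Phi}{A\Phi}=-\Im(1/s_0)\norm\phi^2$, so $\phi=0$. The equation $(1+SA)\Phi=0$ now says that $A^{01}\psi=0$ and $(1+rA^{11})\psi=0$.
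\end{proof}

\subsection{Resonance curve of two sites}\label{SS:two}
For $n\neq0$ put
$$
  A_n(z)=A_n(z,\omega)=\begin{pmatrix}T_z^{00}&T_z^{0n}\\ T_z^{n0}&T_z^{nn}\end{pmatrix}.
$$
This operator equals its transpose with respect to the bilinear form $(\phi,\psi)=\int\phi\psi$, and $\Im A_n(z)\geq0$ for $z\in\C_+$. Fix $\lambda_0$ such that $V_\omega-\lambda_0\geq2$ for all $\omega\in\Omega$.

The operator $J=F_0(1-\Delta)^{-1/2}$ belongs to $\clL_p$ \cite[Theorem 4.1]{Si2}, and hence so does $F_mR_z(H_\omega)$. We also allow complex $\omega\in\ell_\infty$. By the resolvent identity, $F_mR_z(H_\omega)$ is a holomorphic $\clL_p$-valued function of $(z,\omega)\in\C\times\ell_\infty$ wherever the resolvent exists. It is also continuous under bounded pointwise convergence of $\omega$, provided the resolvents stay bounded. Since $F_n\to0$ strongly, it follows that
\begin{equation}\label{F:decay}
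  \norm{T_z^{0n}}_p=\norm{T_z^{n0}}_p\to0\quad\text{as } n\to\infty,
\end{equation}
uniformly on compact sets of such pairs $(z,\omega)$.

We use two standard facts about the Cauchy transform of a measure $\nu$ of finite variation $\norm\nu$ with values in a Hilbert space. It has non-tangential limits a.e., and its non-tangential maximal function exceeds $h$ on a set of measure at most $C\norm\nu/h$ (see \cite[Chapter II]{St}, \cite[\S6.1]{Ya}).

\begin{lemma}\label{L:factor}
There are an integer $l$ and a constant $C$ such that for all $m,n$ and $\omega\in\Omega$
$$
  T_z^{mn}=J\Big(\sum_{j<2l}(z-\lambda_0)^jK_j+(z-\lambda_0)^{2l}\int\frac{d\nu(x)}{x-z}\Big)J^*,
$$
where $\norm{K_j}\leq C$ and $\nu$ is an $\clL_2$-valued measure with $\norm\nu\leq C$. In particular, $A_n(\lambda+i0)$ exists in $\clL_p$ for a.e.\ $\lambda$.
\end{lemma}
\begin{proof}
Let $\chi\in C_c^\infty$ be equal to $1$ on the support of $u$, and put $Q_mf=(1-\Delta)^{1/2}(\chi f(\cdot+m))$. Then $F_m=JQ_m$ on $H^1$. Let $R=R_{\lambda_0}(H_\omega)$. The operators $Q_mR^{1/2}$ are uniformly bounded. By the interior elliptic estimate, $\norm{Q_mf}$ is bounded by a constant times the sum of the $L_2$ norms of $f$ and $(H_\omega-\lambda_0)f$ on a ball of fixed radius about $m$. The kernel of $R^k$ is dominated by that of $(1-\Delta)^{-k}$. So $Q_mR^l$ is uniformly bounded in $\clL_2$ if $l>1+d/4$. It remains to use
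$$
  R_z=\sum_{j=0}^{2l-1}(z-\lambda_0)^jR^{j+1}+(z-\lambda_0)^{2l}R^lR_zR^l
$$
and to put $\nu(X)=Q_mR^lE_X^{H_\omega}(Q_nR^l)^*$.
\end{proof}

On the real axis (\ref{F:decay}) can fail, as it does for the free operator with $d=1$. The next lemma is the substitute.

\begin{lemma}\label{L:star}
Fix $\omega\in\Omega$ and a bounded interval $I$. There are functions $C_n$, bounded in $L_2(I)$, and functions $\eps_n$, tending to zero in measure on $I$ as $n\to\infty$, such that for a.e.\ $\lambda\in I$ and all $\phi\in\clK$
$$
  \norm{T^{n0}_{\lambda+i0}\phi}\leq C_n(\lambda)\scal{\phi}{(\Im T_{\lambda+i0})\phi}^{1/2}+\eps_n(\lambda)\norm\phi .
$$
\end{lemma}
\begin{proof}
Let $H=H_\omega$ and $P=E^H_{(-\infty,L]}$ with $L>\sup I$. By the previous proof, the operators $F_nP$ are bounded in $\clL_2$. We split $T^{n0}$ according to $1=(1-P)+PP^{(s)}+PP^{(a)}$. We use repeatedly that $\norm{F_nK}\to0$ for every compact $K$.

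(A) For $\lambda\in I$ the operator $(H-\lambda)^{-1}(1-P)F_0^*$ is compact. So the first part tends to zero.

(B) Given $\eps>0$, choose a compact null set $N\subset(-\infty,L]$ with $\norm{(PP^{(s)}-E^H_N)F_0^*}_2<\eps$. The contribution of $E_N^H$ tends to zero for $\lambda\notin N$, as in (A). The rest of the second part is the Cauchy transform of a measure of variation $O(\eps)$, uniformly in $n$. So the second part tends to zero in measure.

(C) Realize the range of $PP^{(a)}$ as a subspace of $L_2(\R;\ell_2)$ on which $H$ is multiplication by $x$. Then $PP^{(a)}F_n^*\phi$ is a function $x\mapsto\clE_n(x)\phi$, where the $\clE_n$ are bounded in $L_2(\R;\clL_2)$. Also $\Im T_{\lambda+i0}=\pi\clE_0(\lambda)^*\clE_0(\lambda)$ a.e.\ on $I$. Let $W_n$ be the boundary value of the Cauchy transform of $\clE_n^*$. These functions are bounded in $L_2(\R;\clL_2)$. The third part is
$$
  W_n(\lambda)\clE_0(\lambda)+\int\clE_n(x)^*\,\frac{\clE_0(x)-\clE_0(\lambda)}{x-\lambda-i0}\,dx,
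$$
and it suffices to show that the integral tends to zero in measure.

Write $\clE_0=Y+Y'$, where $Y$ is smooth with compact support and $\norm{Y'}_{L_2}<\eps$. For fixed $\lambda$ the difference quotient of $Y$ belongs to $L_2(\R;\clL_2)$. So the contribution of $Y$ has the form $F_nK$ with $K$ compact, and tends to zero. The contribution of $Y'$ is the Cauchy transform of $\clE_n^*Y'$ minus $W_nY'$. Both $\clE_n^*Y'$ and $W_nY'$ have $L_1$ norm $O(\eps)$, uniformly in $n$.
\end{proof}

\section{Resonance points along a Brownian path}\label{S:BM}

In this section $\omega\in\Omega$ and $z_0\in\C_+$ are fixed. Let $z_t$ be Brownian motion started at $z_0$, and let $\tau$ be the time when it hits $\R$. Probabilities refer to this motion and are denoted by $\Pr$. The law of $z_\tau$ is equivalent to Lebesgue measure.

\subsection{Continuation of resonance points}
Let $f$ be a germ at $z_0$ of a holomorphic function with values in a Banach space. We write $f_t$ for the value at time $t<\tau$ of its analytic continuation along the path, and $f_\tau$ for the limit as $t\uparrow\tau$, whenever these exist.

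\begin{lemma}\label{L:log}
Let $0<\delta<\eps<C$. Consider the event that there are times $t'<t<\tau$ such that $f$ continues up to time $t$, $\norm f<C$ on $[0,t]$, $\norm{f_{t'}}\geq\eps$ and $\norm{f_t}\leq\delta$. Its probability is at most
$$
  \log(C/\eps)/\log(C/\delta).
$$
In particular, if $f(z_0)\neq0$, then almost surely $f_t$ is bounded away from zero on every interval $[0,\sigma)$ on which it exists and is bounded.
\end{lemma}
\begin{proof}
The path lifts to a Brownian motion on the Riemann surface of $f$, up to the time when the continuation fails. On this surface $\log\norm f$ is subharmonic. Start at the first time when $\norm{f_t}\geq\eps$, and stop when $\norm{f_t}$ reaches $\delta$ or $C$. During this time $\log(C/\norm{f_t})$ is a bounded non-negative supermartingale with initial value at most $\log(C/\eps)$. The maximal inequality gives the bound. For the last claim let $\delta\to0$ and then $C\to\infty$.
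\end{proof}

A sequence of continuous processes on $[0,\tau]$ will be called \emph{tight} if for every $\eps>0$ there is a compact set which, for all large $n$, contains the whole trajectory of the $n$-th process with probability at least $1-\eps$.

The processes $A_{n,t}=A_n(z_t)$ are tight in $\clL_p$, and $A_{n,\tau}=A_n(z_\tau+i0)$ almost surely. Indeed, by the weak type inequality, the Cauchy transforms in Lemma \ref{L:factor} are bounded in the Hardy class $H^{1/2}$ for harmonic measure at $z_0$. So they converge along the path to their non-tangential limits, and by Doob's inequality their suprema along the path are bounded in probability; see \cite{Du}. Finally, the set $\{JKJ^*:\norm K\leq C\}$ is compact in $\clL_p$.

A resonance point of an operator depending on parameters is \emph{unsplit} if, under all small changes of the parameters, it remains a single resonance point of the same multiplicity. Simple resonance points are unsplit.

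\begin{lemma}\label{L:lift}
{\rm(i)} Let $B$ be an $\clL_p(\clK)$-valued germ at $z_0$ which almost surely continues to a continuous process on $[0,\tau]$. Let $r$ be an unsplit resonance point of $B(z_0)$ of multiplicity $m$. Then almost surely $r$ continues to a continuous process on $[0,\tau]$, and $r_t$ is a resonance point of $B_t$ of multiplicity $m$ for all $t\leq\tau$.

{\rm(ii)} Let $B_n$ be a tight sequence of such germs, and let $(B_n(z_0),r_n)$ stay in a compact subset of $\clS$. Then $(B_{n,t},r_{n,t})$ is tight in $\clS$.
\end{lemma}
\begin{proof}
(i) Let $[0,\sigma)\subset[0,\tau)$ be the maximal interval on which $r$ continues as an unsplit point of multiplicity $m$. Since $|1/r_t|\leq\norm{B_t}$, Lemma \ref{L:log} applied to $1/r$ shows that $r_t$ is bounded on $[0,\sigma)$. So the continuation of the germ
$$
  h=\partial_s^m\detp(1+sB)\big|_{s=r}
$$
is bounded. By Lemma \ref{L:log} it is also bounded away from zero.

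The cluster set of $r_t$ as $t\uparrow\sigma$ is connected and consists of resonance points of $B_\sigma$, so it is one point. The bound on $h$ shows that its multiplicity is exactly $m$. Suppose that $\sigma<\tau$. For $z$ in a small disc about $z_\sigma$ this point gives a group of $m$ resonance points. They coincide on a non-empty open subset of the disc, and hence on all of it. This contradicts maximality.

(ii) Apply the quantitative part of Lemma \ref{L:log}, first to $1/r_n$ and then to $h_n$.
\end{proof}

\subsection{Transfer of persistence}
Let $n\to\infty$ along a sequence, and let $\{a,b\}=\{0,1\}$. In this subsection points of $\C^2$ are written as $(s_a,s_b)$. Suppose that the pairs
$$
  (A_n^{aa}(z_0),\alpha_n),\qquad(A_n^{bb}(z_0),\beta_n)
$$
stay in a compact subset of $\clS$. The resonance curve of the block diagonal part of $A_n(z_0)$ has a node at $(\alpha_n,\beta_n)$. By (\ref{F:decay}), for large $n$ the function $D_{A_n(z_0)}$ has a unique critical point close to $(\alpha_n,\beta_n)$. Let $c_n$ be its critical value.

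\begin{prop}\label{P:transfer}
If $c_n\neq0$ for all large $n$, then
$$
  \Pr\big(\alpha_{n,\tau}\text{ is persistent for }A_{n,\tau}\text{ and }\beta_{n,\tau}\text{ is not}\big)\to0 .
$$
\end{prop}
\begin{proof}
By Lemma \ref{L:lift}, the processes $(A_n^{aa},\alpha_n)$ and $(A_n^{bb},\beta_n)$ are tight in $\clS$. Let $\clG_n$ be the event that $\alpha_{n,\tau}$ is persistent. Call a sequence of random variables \emph{negligible} if its product with the indicator of $\clG_n$ tends to zero in probability. We use two principles.

First, let $f_n$ be germs whose continuations form a tight sequence. Then Lemma \ref{L:log} shows that
\begin{equation}\label{F:back}
  \norm{f_{n,\tau}}\text{ is negligible}\quad\Longrightarrow\quad\sup_{t\leq\tau}\norm{f_{n,t}}\text{ is negligible.}
\end{equation}

Second, suppose that some events contained in $\clG_n$ have probabilities which do not tend to zero. Along a subsequence we can pick one path from each of them, in such a way that the terminal values of finitely many given tight processes converge and finitely many given negligible variables tend to zero. By Lemma \ref{L:star} we can also ensure that $A=\lim A_{n,\tau}$ satisfies (\ref{F:star}), so that Proposition \ref{P:lines} applies to $A$. We call this \emph{passing to a limit}, and denote the limits of terminal values by letters without indices. A continuous function of the terminal values is negligible if it vanishes in every such limit.

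(A) \emph{A persistent point is decoupled from the other site.} Let $\Pi_n$ be the Riesz projection of $A_n^{aa}$ at $-1/\alpha_n$. Pass to a limit. By Lemma \ref{L:R}(ii), the curves $\clC(A_{n,\tau})$ coincide with their real parts in a fixed neighbourhood of $(\alpha,0)$. By Lemma \ref{L:R}(i), so does $\clC(A)$. There it is a graph over $s_b$. So Proposition \ref{P:lines} shows that it is the line $s_a=\alpha$, and that $A^{ba}\Pi=0$. By (\ref{F:back}), $\sup_t\norm{A_{n,t}^{ba}\Pi_{n,t}}$ is negligible. By transposition the same is true of $\Pi_nA_n^{ab}$.

Let $\hat A_n$ be obtained from $A_n$ by subtracting $A_n^{ba}\Pi_n$ and $\Pi_nA_n^{ab}$ from the off-diagonal blocks. The difference has rank at most two, so
\begin{equation}\label{F:hat}
  \sup_{t\leq\tau}\norm{A_{n,t}-\hat A_{n,t}}_p\ \text{ is negligible.}
\end{equation}

(B) \emph{The decoupled curve has a node which stays bounded.} The operator $1+S\hat A_n$ commutes with the projection $\Pi_n$ in the $a$-th summand, and acts on its range as $1-s_a/\alpha_n$. So $D_{\hat A_n}=(1-s_a/\alpha_n)D'$ with $D'$ entire. On the kernel of this projection and for $s_a=\alpha_n$, the $aa$-block is invertible. Its Schur complement is $1+s_bB_n$, where
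$$
  B_n=A_n^{bb}-\alpha_nA_n^{ba}(1-\Pi_n)(1+\alpha_nA_n^{aa}+\Pi_n)^{-1}A_n^{ab}.
$$
Hence the zeros of $D'(\alpha_n,\cdot)$ are the resonance points of $B_n$, with the same multiplicities.

The continuations of the germs $B_n$ are tight, and $B_n(z_0)-A_n^{bb}(z_0)\to0$ by (\ref{F:decay}). So $B_n(z_0)$ has a resonance point $\gamma_n=\beta_n+o(1)$, and for large $n$ the pairs $(B_n(z_0),\gamma_n)$ stay in a compact subset of $\clS$. By Lemma \ref{L:lift}, $(B_{n,t},\gamma_{n,t})$ is tight in $\clS$. Since $\gamma_{n,t}$ is a simple zero of $D'(\alpha_{n,t},\cdot)$, the point $(\alpha_{n,t},\gamma_{n,t})$ is a node of $\clC(\hat A_{n,t})$ for every $t\leq\tau$.

(C) \emph{The true curve has a neck there.} Use (\ref{F:hat}) and tightness. On $\clG_n$, outside an event of probability $o(1)$, the function $D_{A_{n,t}}$ has a unique critical point close to $(\alpha_{n,t},\gamma_{n,t})$ for every $t\leq\tau$, and it is non-degenerate. Its critical value is continuous on $[0,\tau]$. It is the analytic continuation of a germ with value $c_n\neq0$ at $z_0$. By Lemma \ref{L:log}, it is almost surely non-zero at time $\tau$. From now on, when passing to a limit, we pick paths with this property.

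(D) \emph{The difference $\gamma_{n,\tau}-\beta_{n,\tau}$ is negligible.} Pass to a limit. Then $\hat A=A$, so $\clC(A)$ contains the line $\ell=\{s_a=\alpha\}$ and has a node at $(\alpha,\gamma)$. Apply Lemma \ref{L:R}(iv) with $q=(\alpha,0)$ and with $q'\in\ell$ close to the node. It shows that an open part of the neck from (C) lies in $\clR(A_{n,\tau})$. The neck is connected, so
\begin{equation}\label{F:neck}
  \text{the whole neck lies in }\clR(A_{n,\tau})\text{ for large }n.
\end{equation}
By Lemma \ref{L:R}(i), the second branch of the node lies in $\clR(A)$. It is transversal to $\ell$. By Proposition \ref{P:lines} it is a part of the line $\ell'=\{s_b=\gamma\}$, and there is $\psi\neq0$ with $(1+\gamma A^{bb})\psi=0$ and $A^{ab}\psi=0$.

It follows that $B\psi=A^{bb}\psi$. So $\psi$ spans the range of the Riesz projection $\Pi'$ of $B$ at $-1/\gamma$, and $(1+\gamma A^{bb})\Pi'=0$. This holds in every limit, so by (\ref{F:back})
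$$
  \sup_{t\leq\tau}\norm{(1+\gamma_{n,t}A^{bb}_{n,t})\Pi'_{n,t}}\ \text{ is negligible.}
$$
On a compact subset of $\clS$, and for each small $\rho>0$, the inverse of $1+sA^{bb}$ is uniformly bounded on the circle $|s-\beta|=\rho$. Since $\norm{\Pi'_{n,t}}\geq1$, the point $\gamma_{n,t}$ cannot reach the circle of radius $\rho$ about $\beta_{n,t}$ when the supremum above is small. At $t=0$ it lies inside this circle. This proves the claim.

(E) Suppose that the probability in the proposition does not tend to zero, and pass to a limit in these events. By (D) we have $\gamma=\beta$, so the line $\ell'\subset\clC(A)$ passes through $(0,\beta)$. There $dD_A\neq0$, because $\beta$ is simple. By (\ref{F:neck}), Lemma \ref{L:R}(iv) applies with $q\in\ell'$ close to the node and $q'=(0,\beta)$. So $\beta_{n,\tau}$ is persistent for large $n$. This is a contradiction.
\end{proof}

\section{Resonance curve off the real axis}\label{S:off}

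In this section we verify the hypothesis of Proposition \ref{P:transfer}. We deform the random potential to a compactly supported one, for which a direct calculation is possible.

\subsection{Compactly supported potentials}
Fix a real number $\lambda=-\kappa^2$ with $\kappa>0$ and $|\lambda-\lambda_0|<1$. For $\omega\in\Omega$ we have $H_\omega-\lambda\geq1$, and $T_\lambda(\omega)$ is a positive injective operator. Let $g(x-y)$ be the kernel of $(-\Delta+\kappa^2)^{-1}$. We write $n\to\infty\theta$ if $|n|\to\infty$ and $n/|n|\to\theta$. Then $g(n-y)/g(n)\to e^{\kappa\theta\cdot y}$ locally uniformly in $y$.

Let $\omega$ be finitely supported, let $\phi\in\clK$, and put $f=R_\lambda(H_\omega)F_0^*\phi$. Then $f=g*\varrho$, where $\varrho=F_0^*\phi-V_\omega f$ has compact support. Hence $\norm{T^{n0}_\lambda}=O(g(n))$, and as $n\to\infty\theta$
\begin{equation}\label{F:far}
  \frac{f(x+n)}{g(n)}\to a_\phi(\theta)e^{-\kappa\theta\cdot x},\qquad a_\phi(\theta)=\int e^{\kappa\theta\cdot y}\varrho(y)\,dy,
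\end{equation}
locally uniformly in $x$. For $d=1$, ``a.e.\ $\theta$'' below means both $\theta=\pm1$.

\begin{lemma}\label{L:Rellich}
If $\phi$ is an eigenvector of $T_\lambda(\omega)$, then $a_\phi(\theta)\neq0$ for a.e.\ $\theta$.
\end{lemma}
\begin{proof}
This is Rellich's argument. Suppose that the claim is false, and let $d\geq2$. Since $a_\phi$ is real-analytic on the sphere, it vanishes identically, and so $f=o(g)$ at infinity. Outside a ball, each spherical harmonic component of $f$ is a multiple of $|x|^{1-d/2}K_\nu(\kappa|x|)$, where $K_\nu$ is a Macdonald function. The ratio of this function to $g$ has a non-zero limit at infinity. So $f=0$ outside a ball. If $d=1$, then $f=a_\phi(\theta)g=0$ on a half-line.

On the other hand, $(H_\omega+ru-\lambda)f=0$, where $-1/r$ is the eigenvalue. By unique continuation for bounded potentials \cite[Theorem XIII.63]{RS}, $f=0$. This contradicts $F_0f=T_\lambda\phi\neq0$.
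\end{proof}

\begin{lemma}\label{L:simple}
For every $\mu>0$ there is a finitely supported $\omega^*\in\Omega$ such that all eigenvalues of $T_\lambda(\omega^*)$ in $[\mu,\infty)$ are simple.
\end{lemma}
\begin{proof}
Let $\mu_k(\omega)$ be the $k$-th largest eigenvalue. It tends to zero as $k\to\infty$, uniformly on the compact set $\Omega$. Consider the finitely supported real sequences with $\norm\omega_\infty<M$, in the $\ell_\infty$ metric. The set where $\mu_k$ is simple is open, and it suffices to show that it is dense for each $k$.

In a given open ball choose $\omega$ for which the multiplicity of $\mu_k$ is minimal. Then $\mu_k$ is unsplit at $\omega$. By first order perturbation theory, the compression of
$$
  \partial T_\lambda/\partial\omega_n=-F_0R_\lambda u_nR_\lambda F_0^*
$$
to the eigenspace is scalar for every $n$. If the eigenspace contained two real orthonormal vectors $\phi_1,\phi_2$, then $\int u_nf_1f_2=0$ for all $n$. By (\ref{F:far}) this would give $a_{\phi_1}(\theta)a_{\phi_2}(\theta)=0$ for all $\theta$, contrary to Lemma \ref{L:Rellich}.
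\end{proof}

\subsection{Generic potentials}
The kernel of $T_\lambda(\omega)$ is strictly positive. So its largest eigenvalue is simple and has a positive eigenfunction \cite[\S XIII.12]{RS}. Since $\Omega$ is compact, there is a small disc $U$ about $\lambda_0$ on which this eigenvalue continues to a simple eigenvalue $-1/\beta(z,\omega)$ of $T_z(\omega)$. Here $\omega$ may be any complex sequence within a small fixed $\ell_\infty$ distance of $\Omega$, and the pairs $(T_z(\omega),\beta(z,\omega))$ stay in a compact subset of $\clS$. Put
$$
  \beta_n(z,\omega)=\beta(z,\omega_{\,\cdot+n}).
$$
This is a simple resonance point of $T_z^{nn}(\omega)$.

\begin{defn}
A pair $(z,\omega)\in\C_+\times\Omega$ is \emph{generic} if, under all small perturbations of it in $\C\times\ell_\infty$, every resonance point of $T_z(\omega)$ is unsplit and every node of every curve $\clC(A_n(z,\omega))$ remains a node. The permitted size of the perturbation may depend on the point or the node.
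\end{defn}

\begin{lemma}\label{L:generic}
Almost every pair $(z,\omega)$ is generic.
\end{lemma}
\begin{proof}
The eigenvalues inside a circle coincide if and only if their centred power sums vanish. A node remains a node if and only if the critical value in (\ref{F:Morse}) vanishes. Since $\clL_p$ is separable, we need to consider only countably many functions $h(A_n(z,\omega))$, with $h$ holomorphic on an open subset of $\clL_p$. We must show that such a function vanishes near almost every one of its zeros.

Let $k$ be this function or one of its partial derivatives, and let $\partial$ be the derivative in $z$ or in one $\omega_m$. The Borel set $\{k=0,\ \partial k\neq0\}$ has countable sections in that variable, so it is null by (AC). Hence at almost every zero all partial derivatives vanish. The function then vanishes at all points of a small ball in $\C\times\ell_\infty$ which differ from the centre in finitely many coordinates. By continuity under bounded pointwise convergence, it vanishes on the whole ball.
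\end{proof}

\begin{prop}\label{P:open}
Let $(z_0,\omega)$ be generic with $z_0\in U\cap\C_+$, and let $\alpha$ be a resonance point of $T_{z_0}(\omega)$. Then $\alpha$ is simple. Let $c_n$ be the critical value of $D_{A_n(z_0,\omega)}$ near $(\alpha,\beta_n(z_0,\omega))$. For a.e.\ $\theta$, if $n\to\infty\theta$, then $c_n\neq0$ for all large $n$.
\end{prop}
\begin{proof}
(A) Let $m$ be the multiplicity of $\alpha$. With positive probability, Brownian motion from $z_0$ hits $\R$ before leaving $U$. So by Lemma \ref{L:lift} there is a path in $U$, from $z_0$ to a real point $\lambda$, along which $\alpha$ continues with multiplicity $m$. By the identity theorem it is unsplit in all variables at every point of this path. We obtain an unsplit eigenvalue $\mu>0$ of $T_\lambda(\omega)$ of multiplicity $m$.

Let $C=2M\norm{\sum u_n}_\infty$. Choose $\omega^*$ as in Lemma \ref{L:simple} for the number $e^{-C}\mu$, and put $\omega^t=(1-t)\omega+t\omega^*$. By Rellich's theorem \cite[Chapter VII]{Ka}, $\mu$ continues to an analytic eigenvalue $\mu(t)$ of $T_\lambda(\omega^t)$ as long as it stays away from zero. For a corresponding unit eigenvector $\phi$,
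$$
  |\mu'(t)|\leq C\norm{R_\lambda F_0^*\phi}^2\leq C\mu(t),
$$
because $0\leq R_\lambda\leq1$. So $\mu(t)$ exists on $[0,1]$, and $\mu(1)\geq e^{-C}\mu$. Its multiplicity equals $m$ except at finitely many points, where it is larger. At $t=1$ it is simple. Hence $m=1$.

Going round the exceptional values of $t$ by small detours in the complex plane, we obtain a compact path in $\C\times\ell_\infty$ from $(z_0,\omega)$ to $(\lambda,\omega^*)$ along which $\alpha$ is simple.

(B) By (\ref{F:decay}), for large $n$ the critical value near $(\alpha,\beta_n)$ is defined and holomorphic near each point of this path. If it vanishes at the generic pair $(z_0,\omega)$, then it vanishes near that pair, and hence along the whole path. So it suffices to show that $\clC(A_n(\lambda,\omega^*))$ has no node close to $(\alpha,\beta_n)$. From now on all quantities are taken at $(\lambda,\omega^*)$.

(C) Let $\phi$ be a real unit eigenvector of $T_\lambda$ for $-1/\alpha$, and let $\psi_n$ be the positive unit eigenvector of $T^{nn}_\lambda$ for $-1/\beta_n$. Then $\psi_n$ converges to the positive eigenvector $\psi$ of $T_\lambda(0)$. By (\ref{F:far}),
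\begin{equation}\label{F:amp}
  \frac{(\psi_n,T_\lambda^{n0}\phi)}{g(n)}\to a_\phi(\theta)\int\psi(x)u(x)^{1/2}e^{-\kappa\theta\cdot x}\,dx .
\end{equation}
By Lemma \ref{L:Rellich} the limit is non-zero for a.e.\ $\theta$. Fix such a direction.

In a neighbourhood of $(\alpha,\beta_n)$ of fixed size, take the Schur complement of $S^{-1}+A_n$ on the span of $(\phi,0)$ and $(0,\psi_n)$. Since $\norm{T_\lambda^{n0}}=O(g(n))$, it is a symmetric matrix $\left(\begin{smallmatrix}x&w\\w&y\end{smallmatrix}\right)$ with
$$
  x=\frac1{s_0}-\frac1\alpha+O(g(n)^2),\qquad y=\frac1{s_1}-\frac1{\beta_n}+O(g(n)^2),
$$
$$
  w=(\psi_n,T_\lambda^{n0}\phi)+O(g(n)^2).
$$
The remainders are holomorphic, so their derivatives obey the same bound on a smaller neighbourhood. For large $n$, therefore, $x$ and $y$ are local coordinates, and $w\neq0$ by (\ref{F:amp}). Up to a non-vanishing factor, $D_{A_n}$ equals $xy-w^2$. At a node we would have $y=2w\,\partial_xw$, $x=2w\,\partial_yw$ and $xy=w^2$. Hence $4\,\partial_xw\,\partial_yw=1$. This is impossible for large $n$, since both derivatives are $O(g(n)^2)$.
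\end{proof}

\section{Resonance points and singular spectrum}\label{S:main}

In this section we prove the theorem stated in the introduction.

\subsection{Either all resonance points are real or none is}

\begin{lemma}\label{L:persist}
For a.e.\ $(\lambda,\omega)$ and all $n\neq0$, every real simple resonance point of $T_{\lambda+i0}(\omega)$ is persistent for $A_n(\lambda+i0,\omega)$.
\end{lemma}
\begin{proof}
Fix $n$, $\lambda$ and all coordinates other than $\omega_n$. Suppose that the boundary values $A$ and $A'$ exist for the values $\omega_n$ and $\omega_n+t$, and put $S_t=\diag(0,t)$. By the resolvent identity, $1+S_tA$ is invertible and
$$
  1+(S+S_t)A=(1+SA')(1+S_tA).
$$
So $D_{A'}(s_0,s_1)$ and $D_A(s_0,s_1+t)$ differ by a non-vanishing factor.

The points of $\clC(A)$ with $s_1\in\R$ and $\partial D_A/\partial s_0\neq0$ are covered by countably many graphs $s_0=r(s_1)$ over discs centred on $\R$. Each function $r$ is real either on the whole real diameter or at only countably many of its points. So for all but countably many $t$, the graph through any real simple resonance point of $(A')^{00}$ contains a real arc. Such a point is persistent by Lemma \ref{L:R}(ii),(iii).

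The set of $(\lambda,\omega)$ for which the graph through some real simple resonance point has a non-real Taylor coefficient is Borel. We have shown that its sections in the variable $\omega_n$ are countable. By (AC) it is null.
\end{proof}

We need M.\,G.\,Krein's completeness theorem \cite[Chapter V, \S4]{GK} in the following form. Let $B$ be compact with $\Im B\geq0$. If $\Im B$ and the negative part of $\Re B$ are of trace class, then the root vectors of $B$, including those for the eigenvalue zero, span a dense subspace.

\begin{lemma}\label{L:Krein}
Fix $\omega$. For a.e.\ $\lambda$, if all resonance points of $T_{\lambda+i0}$ are real, then $T_{\lambda+i0}$ is self-adjoint.
\end{lemma}
\begin{proof}
Let $\lambda<L$ and $P=E^{H_\omega}_{(-\infty,L]}$. The operator $F_0P$ is of trace class \cite[Theorem B.9.2]{Si1}, so $F_0P=KK'$ with $K,K'\in\clL_2$. Since $K'R_zK'^*$ has boundary values a.e., the boundary value of $F_0PR_zF_0^*$ is of trace class for a.e.\ $\lambda$. The remaining part $F_0(1-P)(H_\omega-\lambda)^{-1}F_0^*$ is non-negative. So Krein's theorem applies to $T_{\lambda+i0}$. For an operator $B$ with $\Im B\geq0$, every root vector for a real eigenvalue is an eigenvector and is annihilated by $\Im B$. The claim follows.
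\end{proof}

\noindent{\it Proof of part {\rm(i)} of the Theorem.}
Fix $\omega$ such that Lemma \ref{L:persist} holds for a.e.\ $\lambda$ and $(z,\omega)$ is generic for a.e.\ $z$. Almost every $\omega$ has these properties.

(A) We claim that for a.e.\ starting point $z_0$, almost surely every resonance point of $T_{z_\tau+i0}$ equals $\alpha_\tau$ for some resonance point $\alpha$ of $T_{z_0}$.

Fix $t>0$. Consider Brownian paths on $[0,t]$ which stay in $\C_+$, with the starting point distributed according to area. This measure is invariant under reversal of time. By Lemma \ref{L:lift}, along almost every path all resonance points at the initial point continue with constant multiplicity. So the same is true backwards from the terminal point. Hence for a.e.\ $z_0$, almost surely, for all rational $t<\tau$ every resonance point of $T_{z_t}$ is of the form $\alpha_t$.

Now let $r$ be a resonance point of $T_{z_\tau+i0}$, and draw a small circle which isolates it. For $t$ close to $\tau$, the operator $T_{z_t}$ has a resonance point inside this circle and none on it. So some $\alpha_t$ stays inside the circle for all $t$ close to $\tau$, and then $\alpha_\tau=r$.

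(B) Fix $z_0\in U\cap\C_+$ as in (A), with $(z_0,\omega)$ generic. By Proposition \ref{P:open}, the countably many resonance points of $T_{z_0}$ are simple, and there is one direction $\theta$ which serves for all of them. Let $n\to\infty\theta$, and let $\alpha,\alpha'$ be two of these points. Apply Proposition \ref{P:transfer} first with $a=0$ to the pair $\alpha,\beta_n$, and then with $a=1$ to the pair $\beta_n,\alpha'$. This gives
$$
  \Pr\big(\alpha_\tau\text{ is persistent for }A_{n,\tau}\text{ and }\alpha'_\tau\text{ is not}\big)\to0 .
$$
By Lemma \ref{L:lift}, $\alpha_\tau$ and $\alpha'_\tau$ are simple. By Lemmas \ref{L:persist} and \ref{L:R}(iii), almost surely each of them is persistent if and only if it is real. So the probability above does not depend on $n$, and
$$
  \Pr(\alpha_\tau\in\R,\ \alpha'_\tau\notin\R)=0 .
$$

(C) The law of $z_\tau$ is equivalent to Lebesgue measure. So (A) and (B) show that for a.e.\ $\lambda$, either all resonance points of $T_{\lambda+i0}$ are real or none is. It remains to apply Lemma \ref{L:Krein}. \qed

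\subsection{Purity of absolutely continuous spectrum}
The next lemma is well known.

\begin{lemma}\label{L:cyclic}
Let $H=-\Delta+V$ with $V$ real and bounded. Then the range of each $F_n^*$ is cyclic for $H$. The set $\Sigma_\omega$ is an essential support of the absolutely continuous spectrum of $H_\omega$, and it changes only by a null set when one coordinate of $\omega$ is changed.
\end{lemma}
\begin{proof}
Suppose that the orthogonal complement of the cyclic subspace is non-zero. Then it contains a vector $f\neq0$ with bounded spectral support. The function $\Psi(\cdot,t)=\cosh(t\sqrt H)f$ solves $(-\Delta-\partial_t^2+V)\Psi=0$ in $\R^{d+1}$ and vanishes on the product of a ball with $\R$. By unique continuation $f=0$, a contradiction.

It follows that for every $n$, the set where $T^{nn}_{\lambda+i0}$ exists and is not self-adjoint is an essential support. When $\omega_n$ is increased by $t$, this boundary value $T$ is replaced a.e.\ by $(1+tT)^{-1}T$, which is self-adjoint if and only if $T$ is.
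\end{proof}

\noindent{\it Proof of parts {\rm(ii)} and {\rm(iii)} of the Theorem.}
Let $\omega$ be such that (i) holds for a.e.\ $\lambda$ and $X\setminus\Sigma_\omega$ is null. Then there is a null set $N$ such that, for $\lambda\in X\setminus N$, the operator $T_{\lambda+i0}$ exists and has no real resonance points. Put $H^r=H_\omega+ru$. For every real $r$, the function
$$
  F_0R_z(H^r)F_0^*=(1+rT_z)^{-1}T_z
$$
has a finite boundary value at each point of $X\setminus N$. By the theorem of de la Vall\'ee Poussin and cyclicity, $H^r$ has no singular spectrum in $X\setminus N$.

The set $N$ is handled by spectral averaging \cite{CH}. The Poisson formula gives
$$
  \frac1\pi\int_\R F_0R_z(H^r)F_0^*\,\frac{dr}{1+r^2}=(1-iT_z)^{-1}T_z,
$$
and the right hand side has norm at most one. So the averaged spectral measure is absolutely continuous. By cyclicity, $E_N^{H^r}=0$ for a.e.\ $r$.

Thus $H^r$ has no singular spectrum in $X$ for a.e.\ $r$. After removal of a $\mbP$-null set, the Borel set of $\omega$ for which (ii) fails therefore has Lebesgue null sections in the variable $\omega_0$. By (AC) it is null. This proves (ii).

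Now let the $\omega_n$ be independent. By Lemma \ref{L:cyclic} and Kolmogorov's zero-one law, the measure of $\Sigma_\omega\cap I$ is almost surely constant for every rational interval $I$. So there is a Borel set $\Sigma$ which almost surely differs from $\Sigma_\omega$ by a null set. For any such $\Sigma$, almost surely $E^{H_\omega}_{\R\setminus\Sigma}P^{(a)}=0$, and $E^{H_\omega}_\Sigma P^{(s)}=0$ by (ii). This proves (iii). \qed

\subsection{Singular spectral shift function}
Let $V=\sum v_nu_n$ be a finite sum with real coefficients of arbitrary signs. We regard $\xi$, $\xi^{(a)}$ and $\xi^{(s)}$ for the pair $H_\omega,H_\omega+V$ as measures on bounded Borel sets, defined as in (\ref{F:xi}). The traces exist by \cite[Theorem B.9.2]{Si1}.

\begin{cor}
Let the $\omega_n$ be independent, and let $\Sigma$ be as in the Theorem. Then almost surely
$$
  \xi^{(a)}=\chi_\Sigma\,\xi,\qquad\xi^{(s)}=\chi_{\R\setminus\Sigma}\,\xi .
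$$
\end{cor}
\begin{proof}
For each $s\in[0,1]$ the law of $\omega+sv$ satisfies the hypotheses of (iii), with a larger $M$. By Lemma \ref{L:cyclic} the same set $\Sigma$ serves for it. By Fubini's theorem, almost surely $P^{(a)}(H_\omega+sV)=E_\Sigma^{H_\omega+sV}$ for a.e.\ $s$.
\end{proof}

So for these operators the flow of singular spectrum takes place entirely outside the essential support of the absolutely continuous spectrum.

\section{Two examples}

The first example is a model in which absolutely continuous spectrum is known to exist.

\begin{thm}
Let $d=3$, and let $u\geq0$ be smooth, non-zero and supported in $\{|x|<1/3\}$. Let $\omega_n=a_n\eta_n$, where the $\eta_n$ are bounded, independent and identically distributed with an even density, and
$$
  0<|a_n|\leq C(1+|n|)^{-1/2-\eps}
$$
for some $\eps>0$. Then almost surely the spectrum of $H_\omega$ on $[0,\infty)$ is purely absolutely continuous.
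\end{thm}
\begin{proof}
After rescaling, this is the model of \cite[\S4, Example 3]{De}. It is shown there that almost surely the hypotheses of \cite[Theorem 3.1]{De} hold. The proof of that theorem shows that, for each compact interval in $(0,\infty)$, a spectral density of a compactly supported perturbation of $H_\omega$ has locally integrable logarithm inside the interval. Such perturbations preserve the absolutely continuous part. So $[0,\infty)\setminus\Sigma_\omega$ is almost surely null, and part (ii) of the Theorem applies.
\end{proof}

As is noted in \cite[\S3]{De}, the deterministic hypotheses used there allow embedded singular spectrum.

The second example shows that the Theorem does not follow from positivity, cyclicity and independence alone. Consider $-\Delta+\sum_{n\in\Z}\omega_n\chi_{[n,n+1]}(x_1)$ on the strip $\R\times(0,\pi)$ with Dirichlet conditions. Let the $\omega_n$ be independent and uniformly distributed on $[-2^{-|n|},0]$. Separation of variables gives the direct sum of the operators $h_\omega+k^2$, $k\geq1$. Here $h_\omega$ is a one-dimensional Schr\"odinger operator with a non-zero integrable potential taking values in $[-1,0]$. Its absolutely continuous spectrum has essential support $[0,\infty)$, and it has an eigenvalue in $(-1,0)$. So the operator in the strip almost surely has an eigenvalue in $(3,4)$, inside the essential support $[1,\infty)$.

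What fails in the strip is Lemma \ref{L:Rellich}. The higher transverse modes decay faster than the Green function, and the nodes between different modes are never opened.

\end{document}
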